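\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bm}{\mathbf{m}}

\begin{document}

\title[Doublings in arbitrary codimension]{Doublings of minimal submanifolds in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

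\begin{abstract}
We show that every closed, unstable, nondegenerate minimal submanifold of dimension $k\geq 3$, in any codimension, is a limit with multiplicity two of connected minimal submanifolds. These consist of two sheets joined by $N$ catenoidal necks, and they exist for every large $N$. No symmetry is assumed. We also find the leading correction to their volume and describe the limiting distribution of the necks. As a consequence, for a generic metric near the round one, $\Sph^n$ contains infinitely many closed minimal submanifolds of each dimension $3\leq k\leq n-2$, with bounded volume and unbounded first Betti number.
\end{abstract}

\maketitle

\section{Introduction}

Over the past decade, min-max methods have settled Yau's problem \cite[Problem 88]{Yau} on the abundance of minimal hypersurfaces: every closed Riemannian manifold of dimension between $3$ and $7$ contains infinitely many \cite{MN,IMN,Song}. Far less is known in higher codimension. Minimal surfaces can still be found by parametric methods \cite{SU,PR}, but in the intermediate dimensions $3\leq k\leq n-2$, min-max theory produces only stationary varifolds \cite{Almgren}. The infinite families known in round spheres rely on symmetry or algebraic structure \cite{HL,Zhang}, and perturbation theory \cite{White91} carries only finitely many of them to any given nearby metric. As far as we know, no open set of metrics on $\Sph^n$ was known to admit infinitely many closed minimal submanifolds of such a dimension.

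A different approach to Yau's problem was proposed by Kapouleas \cite{KapSurvey}. Starting from one minimal submanifold, one tries to \emph{double} it, by joining two nearby copies with many small necks. The definition in \cite[Definition 1.1]{KapSurvey} allows any dimension and codimension, but the general theory has been developed for surfaces in three-manifolds. There, following symmetric constructions such as \cite{KY}, Kapouleas and McGrath \cite{LDG} reduced doubling to the construction of singular solutions of the Jacobi equation. Chu and Stern \cite{CS} then doubled two-sided surfaces of index one in generic metrics, and raised the prospect of extending their variational approach to higher dimensions. Beyond three-manifolds, the constructions we know of use the symmetries of the round sphere, as in the work of Kapouleas and Zou \cite{KZ} and of Karpukhin, Kusner, McGrath and Stern \cite{KKMS2} in $\Sph^4$.

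The goal of this paper is to solve the doubling problem for unstable, nondegenerate minimal submanifolds of dimension at least three, in every codimension.

\subsection{The doubling theorem}

Let $\Sigma^k\to(M^n,g)$ be a minimal immersion of a closed connected manifold, with Jacobi operator $J$. We call $\Sigma$ \emph{unstable} if $J$ has a negative eigenvalue, and \emph{nondegenerate} if $\ker J=0$. We write $|\Sigma|$ for the volume.

\begin{theorem}\label{main.thm}
Let $3\leq k<n$, and suppose that $\Sigma$ is unstable and nondegenerate. For every sufficiently large $N$, let $\Sigma_N$ be the closed manifold obtained by removing $N$ disjoint balls from $\Sigma$ and doubling along the boundary. Then there are minimal immersions $\Sigma_N\to M$ that converge to $2\Sigma$ as varifolds, and
\[
|\Sigma_N|=2|\Sigma|-(c_\Sigma+o(1))\,N^{-\frac{2}{k-2}},
\]
where $c_\Sigma>0$ is determined by $J$.
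\end{theorem}

Note that $\Sigma_N$ is connected, with $b_1(\Sigma_N)=2b_1(\Sigma)+N-1$. The Morse index, the normal bundle and the orientability of $\Sigma$ are all unrestricted.

The construction also describes the geometry of $\Sigma_N$. For a nonzero normal vector $b$, let $\Cat_b$ be the $k$-dimensional catenoid whose ends are asymptotic to the two translates of the tangent plane by $\pm b$. The dimensional constant $\kappa$ below is defined in Section \ref{model.sec}.

\begin{theorem}\label{geom.thm}
Set $\tau=N^{-1/(k-2)}$. The necks of $\Sigma_N$ are centered at points $p_1,\dots,p_N\in\Sigma$ with mutual distances at least $cN^{-1/k}$. After passing to a subsequence, there are a $C^1$ normal section $v$ and a bounded probability density $\mu$, concentrated on the set where $|v|$ attains its maximum $a$, such that
\[
Jv+\kappa a^{k-2}\mu v=0,\qquad c_\Sigma=\tfrac{k-2}{k}\kappa a^k,
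\]
and the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The measures $\frac1N\sum_i\delta_{p_i}$ converge to $\mu$, and $|v(p_i)|\geq c>0$ for all $i$.
\item Rescaled by $\tau^{-1}$ about $p_i$, $\Sigma_N$ is $C^2$-close to $\Cat_{v(p_i)}$ on compact sets, uniformly in $i$.
\item For $K$ large, over $\Sigma\setminus\bigcup_iB_{K\tau}(p_i)$ the submanifold $\Sigma_N$ consists of two normal graphs $f_\pm$ with $|\tau^{-1}f_\pm\mp v|\leq CK^{2-k}+o(1)$.
\item If $\Sigma$ is embedded, then self-intersections of $\Sigma_N$ can occur only over points where $|v|=o(1)$.
\end{enumerate}
\end{theorem}

\subsection{Infinitely many minimal submanifolds}

By Theorem \ref{main.thm}, a single unstable, nondegenerate minimal submanifold forces the existence of infinitely many others. In particular, we obtain the following.

\begin{corollary}\label{sphere.cor}
Let $3\leq k\leq n-2$. The round metric on $\Sph^n$ has a $C^\infty$-neighborhood $\mathcal O$ with the following property. For every $g$ in an open dense subset of $\mathcal O$ and every sufficiently large $N$, there is a minimal immersion
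\[
\#_{N-1}(\Sph^1\times\Sph^{k-1})\to(\Sph^n,g)
\]
with volume less than $3|\Sph^k|$. If $n>2k$, these immersions are embeddings for a comeager set of $g\in\mathcal O$.
\end{corollary}

The construction is local, so it follows that every closed $n$-manifold carries a nonempty open set of metrics admitting such immersions.

\begin{remark}
Theorem \ref{main.thm} produces immersions, and we do not claim that they are embedded in general. We also do not treat $k=2$, where the Green's function is logarithmic and the necks are exponentially small. The proof never uses the codimension, but our interest is in the case $n-k\geq2$.
\end{remark}

\subsection{Ideas of the proof}

Our construction has a parallel in the analysis by Karpukhin, McGrath and Stern \cite{KMS} of the doublings of $\Sph^2\subset\Sph^3$ constructed in \cite{KKMS}. They fold a doubling onto a perforated sphere. Even functions then solve a Neumann problem, which barely notices small holes. Odd functions solve a Dirichlet problem, whose first eigenvalue can be pushed up to the critical value by holes of very small total area. The extremal surfaces are those whose holes achieve this at the least cost in area.

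We have no reflection symmetry, but the two sheets split in the same way to leading order. Their average sees only $J$. Their difference sees $J$ together with a potential created by the necks, as in the homogenization theory of \cite{CM}. We again choose the necks so as to lose the least volume.

In higher codimension the difference of the sheets is vector-valued, so there is no positive first eigenfunction to select it. We instead minimize over the sum of the positive subspace of $J$ and one negative direction $y$, and then maximize over $y$ and over the necks. The first step is modelled on the generalized Nehari manifold of \cite{SW}. The whole scheme is a counterpart of the least-energy critical points used by Chu and Stern \cite{CS} for surfaces.

The main difficulty is that the errors in the gluing may add up to much more than the contribution of a single neck. An expansion of the total volume therefore cannot prevent two necks from colliding, or a neck from vanishing at a zero of $v$. We instead compute the force on each neck, and exclude both degenerations by moving necks one at a time. For collisions we adapt Dahlberg's argument for Fekete points \cite{Dahlberg}, and for vanishing we use unique continuation. No nondegeneracy is needed in the positions of the necks.

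\subsection{Organization}
In Section \ref{model.sec} we solve the limiting optimization problem, and in Section \ref{config.sec} we estimate its solutions for configurations of $N$ points. In Section \ref{glue.sec} we construct, for each configuration, a submanifold that is minimal up to finitely many Lagrange multipliers. Section \ref{force.sec} computes its volume and the forces on its necks. In Section \ref{max.sec} we maximize the volume and prove the results stated above.

\section{The limiting optimization problem}\label{model.sec}

Pulling back $g$ by the normal exponential map, we regard $\Sigma$ as the zero section of its normal bundle $\pi\colon E\to\Sigma$. We write
\[
J=\nabla^*\nabla-\Rc,\qquad Q(v)=\int_\Sigma|\nabla v|^2-\langle\Rc v,v\rangle .
\]
Let $W^{1,2}(E)=H_-\oplus H_+$ be the splitting into the negative and positive spectral subspaces of $J$. Then $H_-\neq0$ is finite-dimensional and $Q$ is coercive on $H_+$. We denote by $P_-$ the $L^2$-projection onto $H_-$, by $\Delta$ the trace of the Hessian, and by $\Delta_0$ the Euclidean Laplacian.

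\subsection{The catenoid}
Set
\[
\Gamma(x)=\frac{|x|^{2-k}}{(k-2)|\Sph^{k-1}|},\qquad T=\int_1^\infty\frac{ds}{\sqrt{s^{2k-2}-1}},\qquad \kappa=\frac{|\Sph^{k-1}|}{T^{k-1}},
\]
and let $\psi(b)=\kappa|b|^{k-2}b$. For $b\in\R^{n-k}\setminus\{0\}$ put $\sigma=|b|/T$. The catenoid $\Cat_b\subset\R^k\times\R^{n-k}$ is the union of the graphs of $\pm U_b$ over $\{|x|\geq\sigma\}$, where
\begin{equation}\label{cat.exp}
U_b(x)=\frac bT\int_1^{|x|/\sigma}\frac{ds}{\sqrt{s^{2k-2}-1}}=b-\psi(b)\Gamma(x)+\tilde U_b(x).
\end{equation}
Here $|\partial^j\tilde U_b|\leq C_j|x|^{4-3k-j}$ for $|x|\geq2\sigma$, and the same holds for the derivatives of $\tilde U_b$ in $b$. We use two classical facts (cf.\ \cite{FP}).

\begin{lemma}\label{cat.lem}
\begin{enumerate}[label=\emph{(\roman*)}]
\item As $R\to\infty$, $|\Cat_b\cap\{|x|<R\}|-2|B_R|\to\frac{2\kappa}{k}|b|^k$.
\item Every bounded Jacobi field on $\Cat_b$ is generated by a translation of $\R^n$ and a variation of $b$.
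\end{enumerate}
\end{lemma}

\begin{proof}
Write $h(R)=|U_b|$ on $\{|x|=R\}$. The first variation formula for the position field gives
\[
k\,|\Cat_b\cap\{|x|<R\}|=2|\Sph^{k-1}|R^{k-1}\frac{R+hh'}{\sqrt{1+h'^2}},
\]
and (i) follows because $R^{k-1}h'\to\sigma^{k-1}$.

For (ii), expand in spherical harmonics. In degree $\ell$, solutions behave like $|x|^\ell$ or $|x|^{2-k-\ell}$ on each end. The components of the field orthogonal to $\R^k\times\R b$ are harmonic functions. They vanish in degrees $\ell\geq1$ by the maximum principle, and in degree $0$ they come from translations and from rotations of $b$. For the remaining component, degree $0$ is spanned by vertical translation and dilation. In degree $1$, horizontal translation gives a positive decaying solution, and the other solution grows. In degree $\ell\geq2$, the quotient of a bounded solution by this positive solution tends to zero at both ends, so it vanishes by the maximum principle.
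\end{proof}

\subsection{Minimization in one negative direction}
Let $Y$ be the $L^2$-unit sphere of $H_-$. For $y\in Y$ put
\[
H_y=\R y\oplus H_+,\qquad Z_y=H_-\cap y^\perp .
\]
Let $\mathcal P_A$ be the set of probability densities $\mu$ on $\Sigma$ with $\mu\leq A$. It is compact in the weak-$*$ topology. For $(y,\mu)\in Y\times\mathcal P_A$ define
\[
\I_\mu(v)=Q(v)+\frac{2\kappa}{k}\int_\Sigma\mu|v|^k,\qquad F(y,\mu)=\inf_{H_y}\I_\mu .
\]
Testing with a small multiple of $y$ gives $F\leq-c_0$, where $c_0>0$ is independent of $A$.

\begin{lemma}\label{min.lem}
The function $F\colon Y\times\mathcal P_A\to[-\infty,0)$ is continuous. Suppose that $F(y,\mu)\geq-L$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item There is a unique minimizer $v=v(y,\mu)\in H_y$ with $\int\langle v,y\rangle>0$. It solves
\begin{equation}\label{el}
Jv+\mu\,\psi(v)=\xi\in Z_y .
\end{equation}
Moreover $\|v\|_{L^\infty}+|\xi|\leq C(L)$, and $\|v\|_{W^{2,q}}\leq C(L,A,q)$ for all $q<\infty$.
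\item The map $(y,\mu)\mapsto v$ is continuous with values in $C^1$.
\item If $w\in H_y$ and $Jw+\mu\,D\psi(v)w\in Z_y$, then $w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $v\in H_y$ is a bounded solution of \eqref{el} with $\I_\mu(v)<0$. Then $v\notin H_+$, so each $w\in H_y$ can be written as $w=sv+h$ with $h\in H_+$. By \eqref{el}, $v$ is orthogonal to $H_y$ for the form $Q_v(w)=Q(w)+\kappa\int\mu|v|^{k-2}|w|^2$. Hence
\begin{equation}\label{qv}
Q_v(w)=Q_v(h)\geq Q(h)\geq c\|h\|^2_{W^{1,2}} .
\end{equation}
Convexity gives $\frac2k(|w|^k-|v|^k)\geq|v|^{k-2}(|w|^2-|v|^2)$, so $\I_\mu(w)-\I_\mu(v)\geq Q_v(w)$. Note also that $\int\mu|v|^k=-Q(v)/\kappa>0$. It follows that $\pm v$ are the only minimizers. If $w$ is as in (iii), pairing its equation with $w$ gives
\[
Q_v(w)+\kappa(k-2)\int\mu|v|^{k-4}\langle v,w\rangle^2=0 .
\]
By \eqref{qv} we get $h=0$, and then $s=0$.

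Next, for $t_0<\infty$, minimize $\I_\mu$ over $\{ty+h:|t|\leq t_0,\ h\in H_+\}$. A minimizer $v$ exists by the direct method, and $\|v\|_{W^{1,2}}+\int\mu|v|^k\leq C(t_0)$. It satisfies $Jv+\mu\psi(v)=\xi$ for some $\xi\in H_-$ with $|\xi|\leq C(t_0)$. Kato's inequality gives $\Delta|v|\geq-C|v|-|\xi|$, so $|v|\leq C(t_0)$, and then $\|v\|_{W^{2,q}}\leq C(t_0,A,q)$. Thus these restricted minimizers form a compact set in $C^1$, and the restricted minimum is continuous in $(y,\mu)$. In particular $F$ is upper semicontinuous.

Now suppose $F(y,\mu)\geq-L$. Let $v=ty+h$ satisfy $t\geq0$ and $\I_\mu(v)\leq0$, and put $I=\frac{2\kappa}k\int\mu|v|^k$. Since $Q(v)\leq-I$,
\[
-L\leq\I_\mu(v/2)\leq-(\tfrac14-2^{-k})I,
\]
so $I\leq8L$. Then $-L\leq\I_\mu(v+y)\leq2tQ(y)+C(1+L)$, so $t\leq C(L)$. For $t_0>C(L)$ the restricted minimizer is therefore the global one, which proves (i).

Finally, let $(y_j,\mu_j)\to(y,\mu)$. With this $t_0$, the restricted minimizers for $(y_j,\mu_j)$ converge in $C^1$ to $\pm v$. The constraint $|t|\leq t_0$ is eventually inactive, so they solve \eqref{el}, and by the first paragraph they are global minimizers. This proves (ii) and the continuity of $F$.
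\end{proof}

\subsection{The optimal densities}

\begin{proposition}\label{opt.prop}
There is $A_0$ such that, for $A\geq A_0$, the maximum $F_*\in(-\infty,0)$ of $F$ on $Y\times\mathcal P_A$ and the compact set $\K$ of maximizers are independent of $A$. Define $a>0$ by $F_*=-\frac{k-2}k\kappa a^k$. There are $\theta\in(0,a/4)$ and $r_0>0$, with $2r_0$ less than the injectivity radius of $\Sigma$, such that for all $(y,\mu)\in\K$ the section $v=v(y,\mu)$ has the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $Jv+\mu\psi(v)=0$, $\max|v|=a$, and $\mu$ is concentrated on $\{|v|=a\}$.
\item $|v|$ oscillates by at most $\theta/4$ on each ball of radius $2r_0$.
\item Each component of $\{v\neq0\}$ contains a ball of radius $r_0$ on which $|v|\geq3\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The maximum is finite for large $A$, since $F$ is finite at the uniform density. Let $(y,\mu)$ be a maximizer, and let $(y_s,\mu_s)$, $s\geq0$, be a variation with $y_s$ smooth in $s$ and $\mu_s=\mu+s(\mu'-\mu)$, where $\mu'\in\mathcal P_A$. Let $v_s=t_sy_s+h_s$ be the corresponding minimizers. Then
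\[
0\geq F(y_s,\mu_s)-F(y,\mu)\geq\I_{\mu_s}(v_s)-\I_\mu(t_sy+h_s).
\]
Dividing by $s$ and using Lemma \ref{min.lem}(ii), we obtain
\[
2t_0\int\langle\xi,\dot y_0\rangle+\frac{2\kappa}k\int(\mu'-\mu)|v|^k\leq0 .
\]
Hence $\xi=0$, and $\mu$ maximizes $\int\mu'|v|^k$ over $\mu'\in\mathcal P_A$.

Pairing \eqref{el} with $v$ gives $F(y,\mu)=-\frac{k-2}k\kappa\int\mu|v|^k$. Since $F\leq-c_0$, we have $\max|v|\geq c>0$, independently of $A$. Also
\begin{equation}\label{bochner}
\tfrac12\Delta|v|^2=|\nabla v|^2-\langle\Rc v,v\rangle+\kappa\mu|v|^k .
\end{equation}
If $\mu$ is not concentrated on the set where $|v|$ is maximal, then $\mu=A$ in a neighborhood of that set. Evaluating \eqref{bochner} at a maximum point gives $\kappa Ac^{k-2}\leq\|\Rc\|_{L^\infty}$, which fails for large $A$. So $\mu$ is concentrated on that set. There $\Delta|v|^2=0$ almost everywhere, and \eqref{bochner} bounds $\mu$ independently of $A$. This proves the first assertion and (i).

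On the open set $\{|v|<a\}$ we have $Jv=0$, so $v$ is smooth there. If the zero set of $v$ had positive measure, then $v$ would vanish to infinite order at one of its density points. By Aronszajn's unique continuation theorem \cite{Aronszajn}, which applies to systems with $|\nabla^*\nabla v|\leq C|v|$, the section $v$ would vanish on a component of $\{|v|<a\}$. This is impossible, because such a component has boundary points where $|v|=a$. So the zero set is null. By compactness of $\K$, the measure of $\{|v|\leq4\theta\}$ tends to zero with $\theta$, uniformly on $\K$.

On the other hand, let $\Omega$ be a component of $\{v\neq0\}$. Testing the equation with $v1_\Omega$ gives $\int_\Omega|\nabla v|^2\leq C\int_\Omega|v|^2$, so the Sobolev inequality gives $|\Omega|\geq c$. For small $\theta$, each component thus contains a point with $|v|>4\theta$. Choosing $r_0$ by the uniform $C^1$ bound gives (ii) and (iii).
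\end{proof}

\section{Configurations of necks}\label{config.sec}

In Sections \ref{config.sec}--\ref{force.sec} we fix $\delta,\vartheta\in(0,1)$ and take $N$ large in terms of them. Constants may depend on $\delta$ and $\vartheta$, and all estimates are uniform in the configuration. We use the scales
\[
\tau=N^{-\frac1{k-2}},\quad r_*=N^{-\frac1{k-1}},\quad d=N^{-\frac1k},\quad \rho=\frac{\delta d}{100},\quad \eps=d^{1+\frac1k}.
\]
For large $N$ they satisfy
\begin{equation}\label{scales}
\tau\ll r_*\ll\rho,\qquad d^{3/2}+r_*\log N+\tau^{1-\frac1k}\leq C\eps,\qquad \eps\ll d .
\end{equation}

Fix a smooth cutoff $\eta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Given $p=(p_1,\dots,p_N)\in\Sigma^N$, let $\beta_i$ be the multiple of $\eta(2\,\dist(\cdot,p_i)/\rho)$ with integral one, and put $\mu_p=\frac1N\sum_i\beta_i$. Write $\mathrm{sep}(p)=\min_{i\neq j}\dist(p_i,p_j)$, and abbreviate $v=v(y,\mu_p)$ and $b_i=v(p_i)$. We work on the open set
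\[
\U_\vartheta=\Big\{(y,p):\ \mathrm{sep}(p)>\tfrac{\delta d}5,\ \ F(y,\mu_p)>F_*-2,\ \ |b_i|>\vartheta\text{ for all }i\Big\}.
\]
On this set $\mu_p\leq C$, so $v$ is bounded in $C^{1,1/2}$. The bound for $|v|$ itself is independent of $\delta$ and $\vartheta$.

Near $p_i$ we use normal coordinates $x$ on $\Sigma$, and we trivialize $E$ by radial parallel transport, with fiber coordinate $z$. In these coordinates
\begin{equation}\label{metric}
g=g_{\mathrm{eucl}}+O(|x|^2+|z|),\qquad \partial_xg=O(|x|+|z|).
\end{equation}
The kernel $G$ of $J^{-1}$ satisfies the standard parametrix estimates
\[
|\nabla_1^j\nabla_2^lG|\leq C\,\dist^{2-k-j-l},\qquad |\partial^j(G(x,p_i)-\Gamma(x)\,\mathrm{Id})|\leq C|x|^{3-k-j}.
\]
By the separation condition, the sum $\frac1N\sum\dist(x,p_j)^{-s}$ over those $j$ with $\dist(x,p_j)\geq\rho$ is at most $C$ for $s<k$, and at most $Cd^{k-s}\log N$ for $s\geq k$.

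The section that will describe the two sheets is obtained from \eqref{el} by concentrating the sources at the points:
\[
u=J^{-1}\xi-\frac1N\sum_jG(\cdot,p_j)\psi(b_j).
\]
We also need $v$ and $u$ with the $i$-th source removed, namely
\[
V_i=v+\frac1NJ^{-1}\big(\beta_i\psi(v)\big),\qquad W_i=u+\frac1NG(\cdot,p_i)\psi(b_i).
\]

\begin{lemma}\label{field.lem}
Let $(y,p)\in\U_\vartheta$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $|V_i-v|\leq Cd^2$ and $|\nabla(V_i-v)|\leq Cd$.
\item At points with distance at least $3\rho$ from all $p_j$, $j\neq i$,
\[
|W_i-V_i|+|\nabla(W_i-V_i)|\leq Cd^{3/2},\qquad|\nabla^lW_i|\leq C_ld^{2-l}\log N\quad(l\geq2).
\]
Moreover $|P_-(u-v)|\leq Cd^{3/2}$.
\item If $(y,p')\in\U_\vartheta$ and $p'_j=p_j$ for all $j\neq i$, then $\|V_i-V_i'\|_{C^1}\leq Cd^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the bounds on $\nabla^lW_i$ follow directly from the estimates for $G$.

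Suppose $Jw=0$ on $B_{2\rho}(p_j)$. Interior estimates give $|\Delta_0w|\leq C\sup|w|$ on $B_\rho(p_j)$. Since $\beta_j$ is radial, it follows that $|\int\beta_jw-w(p_j)|\leq Cd^2\sup|w|$. On the support of $\beta_j$, the section $\psi(v)$ equals $\psi(b_j)$ plus a bounded linear function of the coordinates, up to $O(d^{3/2})$. Take $w=G(x,\cdot)$ or $w=\nabla_1G(x,\cdot)$, and let $s=\dist(x,p_j)\geq3\rho$. Then
\[
\Big|\int\beta_j\,w\,\psi(v)-w(p_j)\psi(b_j)\Big|\leq C\big(d^{3/2}s^{1-k}+d^2s^{-k}\big).
\]
Summing over $j\neq i$ and dividing by $N$ gives the bound on $W_i-V_i$. The same expansion, tested against $J^{-1}e$ for $e\in H_-$, bounds $P_-(u-v)$.

For (iii), put $w=V_i-V_i'$. By (i) we have $v-v'=w+O(d^2)$. Hence $P_-w$ lies within $Cd^2$ of $\R y$, and
\[
Jw+\Big(\frac1N\sum_{j\neq i}\beta_j\Big)B\,w=\xi-\xi'+O(d^2),\qquad B=\int_0^1D\psi\big(v'+s(v-v')\big)\,ds,
\]
with the error measured in $L^\infty$. Suppose that $d^{-2}(\|w\|_{C^1}+|\xi-\xi'|)\to\infty$ along a sequence. After passing to a subsequence, $(y,\mu_p)$ and $(y,\mu_{p'})$ have a common limit, and so do $v$ and $v'$. Normalize so that $\|w\|_{C^1}+|\xi-\xi'|=1$. The sections $w$ are then bounded in $W^{2,q}$, and their limit contradicts Lemma \ref{min.lem}(iii).
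\end{proof}

Consequently, for $\tau\leq|x|\leq\rho$ in the coordinates at $p_i$, we can write
\begin{equation}\label{u.exp}
u=b_i-\tfrac1N\psi(b_i)\Gamma+R_i,\qquad|R_i|\leq C(d^{3/2}+|x|),\qquad|\partial^lR_i|\leq C_l|x|^{1-l}\quad(l\geq1).
\end{equation}
Since $r_*^{2-k}/N=r_*$, we also have
\begin{equation}\label{r.grad}
\partial R_i=\nabla V_i(p_i)+O(\eps)\qquad\text{for }r_*\leq|x|\leq2r_* .
\end{equation}

\section{Gluing}\label{glue.sec}

\subsection{The initial submanifold}
Let $\Lambda$ be a large constant depending only on the bound for $|v|$. Define $f=\tau u$ outside the balls $B_\rho(p_i)$. For $\Lambda\tau\leq|x|\leq\rho$ in the $i$-th ball, set
\[
f=\tau\Big[b_i-\tfrac1N\psi(b_i)\Gamma(x)+\eta\big(\tfrac{2|x|}\rho\big)\tilde U_{b_i}\big(\tfrac x\tau\big)+\Big(1-\eta\big(\tfrac{|x|}{\Lambda\tau}\big)\Big)R_i\Big].
\]
Since $\frac1N\Gamma(x)=\Gamma(x/\tau)$, the graphs of $\pm f$ attach smoothly to the catenoids $\tau\Cat_{b_i}\cap\{|x|\leq\Lambda\tau\}$. The union is a closed submanifold $S=S(y,p)$ immersed in $E$ and diffeomorphic to $\Sigma_N$.

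Let $r=\min\{\rho,\min_i\dist(\pi(\cdot),p_i)\}$. On $S$ we have $r\geq c\tau$, and the metric $r^{-2}g|_S$ has bounded geometry. We call $\{r\geq2\Lambda\tau\}$ the \emph{sheets} and $\{r\leq4\Lambda\tau\}$ the \emph{necks}. Define the weights
\[
\omega_1=1+\tau^{-1}(\tau/r)^{k-1},\qquad\omega_2=1+\tau^{-2}(\tau/r)^{k+\frac1{2k}} .
\]
They satisfy $r\omega_1\leq C$ and $r\omega_2\leq C\omega_1$, as well as
\begin{gather}
\omega_1^2\leq C(1+\tau^{k-2}r^{-k})\leq C\tau^{-\frac1{2k}}\omega_2,\qquad \tau^2\omega_1^2/r\leq C\tau\omega_2,\label{wt1}\\
(\tau\omega_1+\tau^2\omega_1^3)/r\leq C(\tau/r+\tau^{1/2})\,\omega_2 .\label{wt2}
\end{gather}
By Lemma \ref{field.lem},
\begin{equation}\label{f.bds}
|f|\leq C\tau,\qquad|\nabla f|\leq C\tau\omega_1,\qquad r^l|\nabla^{2+l}f|\leq C_l\tau(\log N+\tau^{k-2}r^{-k}).
\end{equation}

Choose a subbundle transversal to $S$ which is vertical on the sheets, is the Euclidean normal bundle on $\{r\leq\Lambda\tau\}$, and interpolates between the two at scale $\tau$. For a section $\phi$ of this bundle, let $S_\phi$ be obtained by displacing $S$ by $\tau\phi$, linearly in our coordinates. On the sheets, $S_\phi$ consists of the graphs of $f_\pm=\pm f+\tau\phi_\pm$. Fix $\gamma\in(0,1)$ and set
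\[
\|\phi\|_1=\sup|\phi|+\sup\omega_1^{-1}\|\nabla\phi\|_{C^{1,\gamma}},\qquad\|s\|_2=\sup\omega_2^{-1}\|s\|_{C^{0,\gamma}},
\]
where the H\"older norms are the scale-invariant ones on balls of radius comparable to $r$.

\subsection{The constrained problem}
Let $\chi(x)=\eta(2|x|/\Lambda)\,x$. For a submanifold $S'$ near $S$, define $\bc_i(S')\in T_{p_i}\Sigma$ and $\bm(S')\in H_-$ by
\[
\bc_i(S')=\tau^{-k}\int_{S'}\chi(x/\tau),\qquad\langle\bm(S'),e\rangle=\frac1{2\tau}\int_{S'}\langle z,e\circ\pi\rangle\,\pi^*\mathrm{vol}_\Sigma\quad(e\in H_-).
\]
In the second integral, $S'$ is oriented relative to $\Sigma$ so that the sheet $f_+$ counts positively and $f_-$ negatively. Thus the sheets contribute $\frac1{2\tau}\int\langle f_+-f_-,e\rangle$. It is important that $\bc_i$ depends on the configuration only through $p_i$, and that $\bm$ does not depend on it at all.

By symmetry, $\int_{\Cat_b}\partial_e\chi=\alpha(b)e$ for $e\in\R^k$, with $k\alpha(b)=\int_{\Cat_b}\dv\chi$. The function $\dv\chi$ is bounded independently of $\Lambda$, equals $k$ on $B_{\Lambda/2}$, and has integral zero on $\R^k$. Lemma \ref{cat.lem}(i) therefore gives
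\[
\alpha(b)=\tfrac{2\kappa}k|b|^k+O(|b|^{2k-2}\Lambda^{2-k}).
\]
We fix $\Lambda$ so large that $\alpha(b_i)\geq\frac\kappa k|b_i|^k$.

We look for a submanifold $S'=S_\phi$ and multipliers $\lambda_i\in T_{p_i}\Sigma$, $\zeta\in Z_y$ such that
\begin{equation}\label{constrained}
\begin{gathered}
S'\text{ is stationary for }\ |S'|-\tau^k\sum_i\langle\lambda_i,\bc_i(S')\rangle-2\tau^2\langle\zeta,\bm(S')\rangle,\\
\bc_i(S')=0\ \text{ for all }i,\qquad\bm(S')\in\R y .
\end{gathered}
\end{equation}

Since $\Sigma$ is minimal, the volume element of a graph is
\begin{equation}\label{integrand}
1+\tfrac12\big(|\nabla f|^2-\langle\Rc f,f\rangle\big)+O\big(|f|(|f|+|\nabla f|)^2+|\nabla f|^4\big).
\end{equation}
Its Euler--Lagrange operator therefore has the form $Jf+\Q(f)$. Each term of $\Q$ is a smooth function of $(x,f,\nabla f)$ contracted with one of
\begin{equation}\label{q.terms}
f\otimes f,\quad f\otimes\nabla f,\quad\nabla f\otimes\nabla f,\quad f\otimes\nabla^2f,\quad\nabla f\otimes\nabla f\otimes\nabla^2f .
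\end{equation}
Let $\mathcal M(\phi,\lambda,\zeta)$ be $\tau^{-2}$ times the gradient in $\phi$ of the functional in \eqref{constrained}. We take the gradient with respect to a measure that equals $\mathrm{vol}_\Sigma$ on the sheets and is uniformly comparable to the volume of $S$ on the necks. On the sheets,
\[
\mathcal M=\tau^{-1}\big(Jf_\pm+\Q(f_\pm)\big)\mp\zeta .
\]
On the necks, after rescaling by $\tau^{-1}$, the operator $\tau^2\mathcal M$ is smooth with uniform bounds, and it differs by $O(\tau)$ from the corresponding Euclidean operator with $\zeta=0$.

Problem \eqref{constrained} now reads $\Theta(\phi,\lambda,\zeta)=0$, where $\Theta$ consists of $\mathcal M$, the vectors $\bc_i(S_\phi)$, and the component of $\bm(S_\phi)$ in $Z_y$. We use the norms $\|\cdot\|_1$ and $\|\cdot\|_2$ on the domain and the target, together with the maximum norm on the finite-dimensional factors.

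\begin{lemma}\label{error.lem}
We have $\|\Theta(0,0,\xi)\|\leq C\eps$. Moreover, $\|D^2\Theta\|\leq C$ on a ball of fixed radius about $(0,0,\xi)$.
\end{lemma}

\begin{proof}
By \eqref{metric} and \eqref{u.exp}, the rescaled necks and metric differ from the Euclidean catenoid by $O(d^{3/2}+\tau)$. So $\tau^2\mathcal M=O(\eps)$ there.

Next consider the region $2\Lambda\tau\leq r\leq\rho/2$. Here $f=f_0+\tau R_i$ with $f_0=\tau U_{b_i}(x/\tau)$, and also $f=\tau u+\tau\tilde U$ with $\tilde U=\tilde U_{b_i}(x/\tau)$. Let $\Q_0$ be the Euclidean version of $\Q$. Since $Ju=\xi$ and $-\tau\Delta_0\tilde U+\Q_0(f_0)=0$, on the sheet $f_+$ we have
\[
\mathcal M=(J+\Delta_0)\tilde U+\tau^{-1}\big(\Q_0(f)-\Q_0(f_0)\big)+\tau^{-1}(\Q-\Q_0)(f).
\]
The first term is $O((\tau/r)^{3k-4})=O(\tau^2\omega_2)$. The second is $O(\tau^2\omega_1^2/r)$ by \eqref{u.exp}. The third is $O(\tau(\log N+\tau^{k-2}r^{-k}))$ by \eqref{metric}, \eqref{f.bds} and \eqref{q.terms}. By \eqref{scales} and \eqref{wt1}, all three are $O(\eps\omega_2)$.

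For $r\geq\rho/2$, cutting off $\tilde U$ contributes $O((\tau/\rho)^{3k-4}\rho^{-2})=O(d^4)$, and $\tau^{-1}\Q(f)=O(\tau\log N)$. The other sheet and the H\"older seminorms are estimated in the same way.

By symmetry and \eqref{metric}, $\bc_i(S)=O(\tau)$. Also $\bm(S)=P_-u+O(N\tau^k)=P_-v+O(\eps)$, and $P_-v\in\R y$. This proves the first claim.

On the sheets, \eqref{f.bds} and \eqref{q.terms} bound the first two derivatives of $\phi\mapsto\tau^{-1}\Q(\pm f+\tau\phi_\pm)$ by
\begin{equation}\label{dq}
C(\tau\omega_1+\tau^2\omega_1^3)/r,
\end{equation}
for variations of unit norm $\|\cdot\|_1$. This is at most $C\omega_2$ by \eqref{wt2}. The bounds on the necks and for the constraints follow by rescaling.
\end{proof}

\subsection{The linearized operator}

\begin{proposition}\label{lin.prop}
For large $N$, the operator $D\Theta(0,0,\xi)$ is invertible, and its inverse is uniformly bounded.
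\end{proposition}

\begin{proof}
The operator is Fredholm of index zero, so it suffices to prove a uniform lower bound. Suppose that, along a sequence $N\to\infty$, there are $(\phi,\lambda,\zeta)$ of norm one whose images tend to zero. Passing to a subsequence, we may assume that $y$ and $\zeta$ converge, that $\mu_p\to\mu$, and that $v$ converges in $C^1$. We keep the same letters for the limits.

\smallskip
\emph{Step 1: the sheets.} Let $\tilde\phi_\pm=(1-\eta(r/2\Lambda\tau))\phi_\pm$, regarded as sections over all of $\Sigma$, and write
\[
J\tilde\phi_\pm=\pm\zeta+s_\pm .
\]
On the balls $B_{2\Lambda\tau}(p_i)$ we have $s_\pm=\mp\zeta$. Elsewhere $|s_\pm|\leq C\omega_2$, and by \eqref{wt2} and \eqref{dq},
\begin{equation}\label{tail}
\|s_\pm\|_{C^{0,\gamma}}\leq(C/K+o(1))\,\omega_2\qquad\text{on }\{r\geq K\tau\},\quad K\geq4\Lambda .
\end{equation}
The weight $\omega_2$ has integral $O(1/N)$ over each annulus $\{\tau\leq|x|\leq\rho\}$. The estimates for $G$ therefore give
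\begin{equation}\label{potential}
|J^{-1}s|\leq C,\quad|\nabla J^{-1}s|\leq C\omega_1\quad\text{on }\{r\geq\tau\},
\end{equation}
whenever $|s|\leq\omega_2$ on $\{r\geq\tau\}$ and $|s|\leq1$ on $\{r<\tau\}$.

Put $B_i=B_{\tau\log N}(p_i)$, and define
\[
q_i^\pm=N\int_{B_i}s_\pm,\qquad\Phi_\pm=J^{-1}\Big(\pm\zeta+\frac1N\sum_iq_i^\pm\beta_i\Big).
\]
The vectors $q_i^\pm$ are bounded, so we may assume that $\Phi_\pm$ converge in $C^1$. By \eqref{tail} and \eqref{potential}, the part of $s_\pm$ outside $\bigcup B_i$ contributes $o(1)$ to $\tilde\phi_\pm$. Let $p_i$ be the point of $p$ nearest to $x$. Replacing $s_\pm1_{B_j}$ by $\frac1Nq_j^\pm\beta_j$ for all $j\neq i$ changes the potential at $x$ by $O(d)$, and $\frac1Nq_i^\pm\beta_i$ has potential $O(d^2)$. Hence
\begin{equation}\label{near.far}
\tilde\phi_\pm(x)=\Phi_\pm(x)+\int_{B_i}G(x,\cdot)s_\pm+o(1).
\end{equation}
The integral is $O(\min\{1,(\tau/r)^{k-2}\})$. In particular, $\tilde\phi_\pm-\Phi_\pm\to0$ in $L^1$.

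\smallskip
\emph{Step 2: the necks.} Choose any sequence of indices $i$, and rescale by $\tau^{-1}$ about $p_i$. Along a subsequence, $p_i\to p_\infty$, $b_i\to b=v(p_\infty)\neq0$, $\lambda_i\to\lambda_\infty$ and $q_i^\pm\to q^\pm$. By Schauder estimates, $\phi$ converges in $C^{2,\gamma}_{\mathrm{loc}}$ to a bounded field $\varphi$ on $\Cat_b$. Let $\bc=\int\chi$ be the limiting constraint. Then $D\bc[\varphi]=0$, and the Jacobi operator of $\Cat_b$ maps $\varphi$ to the gradient of $\langle\lambda_\infty,\bc\rangle$.

Pair this equation with the Jacobi field of the horizontal translation by $e$. That field is $O(|x|^{1-k})$ and its gradient is $O(|x|^{-k})$, so the boundary terms vanish at infinity. We obtain $\alpha(b)\langle\lambda_\infty,e\rangle=0$, so $\lambda_\infty=0$.

By Lemma \ref{cat.lem}(ii), $\varphi$ is generated by a translation $(e,\dot c)$ and a variation $\dot b$. The constraint gives $\alpha(b)e=0$. By \eqref{cat.exp}, on the two ends
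\[
\varphi_\pm=\dot c\pm\big(\dot b-D\psi(b)\dot b\;\Gamma\big)+o(|x|^{2-k}).
\]
On the other hand, the rescaled sources $\tau^2s_\pm$ are dominated on $B_i$ by $C|x|^{-k-1/(2k)}$, which is integrable at infinity. Passing to the limit in \eqref{near.far} gives
\[
\varphi_\pm=\Phi_\pm(p_\infty)+q^\pm\Gamma+o(|x|^{2-k}).
\]
Write $\Phi_{\mathrm{odd}}=\frac12(\Phi_+-\Phi_-)$. Comparing the two expansions, we find
\begin{equation}\label{match}
\dot c\pm\dot b=\Phi_\pm(p_\infty),\qquad q^\pm=\mp D\psi(b)\,\Phi_{\mathrm{odd}}(p_\infty).
\end{equation}

\smallskip
\emph{Step 3: the limit.} The indices were arbitrary, so $\max_i|\lambda_i|\to0$ and
\[
\max_i\big|q_i^\pm\pm D\psi(v(p_i))\Phi_{\mathrm{odd}}(p_i)\big|\to0 .
\]
The limit sections therefore satisfy
\[
J(\Phi_++\Phi_-)=0,\qquad J\Phi_{\mathrm{odd}}+\mu\,D\psi(v)\Phi_{\mathrm{odd}}=\zeta\in Z_y .
\]
The linearized constraint on $\bm$ and the $L^1$ convergence in Step 1 give $\Phi_{\mathrm{odd}}\in H_y$. By nondegeneracy and Lemma \ref{min.lem}(iii), $\Phi_\pm=0$ and $\zeta=0$.

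By \eqref{match}, every limit $\varphi$ now vanishes. So for each fixed $K$, the rescaled $C^{2,\gamma}$ norm of $\phi$ on $\{r\leq K\tau\}$ tends to zero. Together with \eqref{tail}, this shows that $s_\pm=o(\omega_2)$ in $C^{0,\gamma}$ on the sheets. By \eqref{potential} and Schauder estimates at scale $r$, using $r\omega_2\leq C\omega_1$, we conclude that $\|\phi\|_1\to0$. This contradicts the normalization.
\end{proof}

\begin{corollary}\label{exist.cor}
For large $N$ and $(y,p)\in\U_\vartheta$, problem \eqref{constrained} has a solution $S'(y,p)=S_\phi$ with
\begin{equation}\label{sol.bd}
\|\phi\|_1+\max_i|\lambda_i|+|\zeta-\xi|\leq C\eps .
\end{equation}
It is unique in a ball of fixed radius, and it depends smoothly on $(y,p)$.
\end{corollary}

\begin{proof}
Existence and uniqueness follow from Lemma \ref{error.lem}, Proposition \ref{lin.prop} and the contraction principle. The solution is smooth by elliptic regularity. Problem \eqref{constrained} depends smoothly on $(y,p)$, and its linearization at the solution is invertible. The implicit function theorem thus gives a smooth family of solutions for nearby parameters. Since $S(y,p)$ varies continuously, these are small graphs over the corresponding initial submanifolds, and so they coincide with the solutions already found.
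\end{proof}

Neither $S$ nor the norms depend on $\vartheta$. By uniqueness, the solutions obtained for two values of $\vartheta$ agree on their common domain when $N$ is large.

\section{Volume and forces}\label{force.sec}

We now study the function $\V(y,p)=|S'(y,p)|$ on $\U_\vartheta$.

\begin{lemma}\label{crit.lem}
For large $N$, if $(y,p)$ is a critical point of $\V$, then $S'(y,p)$ is minimal.
\end{lemma}

\begin{proof}
Write $\bm(S')=ty$. Then $t=\int\langle v,y\rangle+o(1)\geq c$, by Lemma \ref{min.lem} and compactness. Differentiating the constraints and using stationarity gives
\begin{equation}\label{dv}
\partial_y\V=2\tau^2t\,\zeta,\qquad\partial_{p_i}\V[e]=-\tau^k\langle\lambda_i,\nabla_e\bc_i\rangle,
\end{equation}
where $\nabla_e\bc_i$ is the derivative in $p_i$ with $S'$ held fixed. Moving $p_i$ with velocity $e$ changes the normal coordinate $x$ at the rate $-e+O(|x|^2)$. Hence, for unit $e$,
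\begin{equation}\label{dc}
\nabla_e\bc_i=-\tau^{-k-1}\int_{S'}(\partial_e\chi)(x/\tau)+O(1)=-\tau^{-1}\big(\alpha(b_i)e+o(1)\big).
\end{equation}
So all the multipliers vanish at a critical point.
\end{proof}

\begin{lemma}\label{vol.lem}
We have $\V(y,p)=2|\Sigma|+\tau^2\big(F(y,\mu_p)+o(1)\big)$.
\end{lemma}

\begin{proof}
Outside the balls $B_{r_*}(p_i)$, Lemma \ref{field.lem} and \eqref{sol.bd} give
\[
\tau^{-1}f_\pm=\pm v+o(1),\qquad\tau^{-1}\nabla f_\pm=\pm\nabla v+O(d+r^{1-k}/N).
\]
The square of the last error has integral $O(d^2+r_*)$. By \eqref{integrand}, this region contributes twice its own volume plus $\tau^2(Q(v)+o(1))$.

Inside $B_{r_*}(p_i)$, the part $K\tau\leq r\leq r_*$ contributes twice its own volume, up to an error
\[
O\Big(\tau^2\int\omega_1^2\Big)=O\big(\tau^k(r_*+K^{2-k})\big).
\]
On the part $r\leq K\tau$, the rescaled submanifold approaches $\Cat_{b_i}$. Letting $N\to\infty$ and then $K\to\infty$, Lemma \ref{cat.lem}(i) shows that the volume over $B_{r_*}(p_i)$ is $2|B_{r_*}(p_i)|+\tau^k(\frac{2\kappa}k|b_i|^k+o(1))$. Summing over $i$ and using $\tau^k=\tau^2/N$ completes the proof.
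\end{proof}

The error in Lemma \ref{vol.lem} may be much larger than the contribution $\tau^k$ of one neck. The next estimate is what allows us to control the necks individually. The radius $r_*$ is chosen so that the field of the neck and the field of the other necks are comparable there.

\begin{proposition}\label{force.prop}
For each $i$,
\[
\nabla_{p_i}\V=\tau^k\Big(\frac{2\kappa}k\nabla|V_i|^k(p_i)+O(\eps)\Big).
\]
\end{proposition}

\begin{proof}
Let $e$ be a unit vector, and consider the horizontal field $X=\eta(|x|/r_*)\,e$ in the coordinates $(x,z)$ at $p_i$. We denote first variations along $X$ by $\delta_X$. We will use repeatedly that $r_*^{k-1}=1/N$, so that
\begin{equation}\label{w1.int}
\tau^2\int_{B_{2r_*}}\omega_1\leq C\tau^kr_*,\qquad\text{and}\qquad\omega_1\leq C\ \text{ on }\{r\geq r_*\}.
\end{equation}

By stationarity,
\[
\delta_X|S'|=\tau^k\langle\lambda_i,\delta_X\bc_i\rangle+2\tau^2\langle\zeta,\delta_X\bm\rangle .
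\]
By \eqref{metric} and the first equality in \eqref{dc}, $\delta_X\bc_i=-\nabla_e\bc_i+O(1)$. By \eqref{sol.bd} and \eqref{dv}, the first term on the right is therefore $\partial_{p_i}\V[e]+O(\tau^k\eps)$.

The exterior derivative of the form defining $\bm$ contains a factor $dz$, and so does its contraction with $X$. Since $|dz|\leq C\tau\omega_1$ along $S'$, we have $|\delta_X\bm|\leq C\int_{B_{2r_*}}\omega_1$. By \eqref{w1.int},
\begin{equation}\label{force1}
\partial_{p_i}\V[e]=\delta_X|S'|+O(\tau^k\eps).
\end{equation}

To compute $\delta_X|S'|$, we subtract $2\int_\Sigma\dv X=0$. By \eqref{metric}, the region $|x|\leq2\Lambda\tau$ contributes $O(\tau^{k+1})$. On each sheet, let $\mathcal G(x,f,\partial f)$ be the volume element minus that of $\Sigma$, relative to Lebesgue measure. Each sheet contributes
\[
\int\partial_x\mathcal G\cdot X+\mathcal G\,\partial_jX^j-\Big\langle\frac{\partial\mathcal G}{\partial(\partial_lf)},\partial_jf_\pm\Big\rangle\partial_lX^j .
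\]
By \eqref{metric} and \eqref{integrand},
\[
|\partial_x\mathcal G|\leq C\big(|x||\partial f_\pm|^2+|f_\pm||\partial f_\pm|+|f_\pm|^2\big)\leq C\tau^2\omega_1,
\]
so the first term is $O(\tau^kr_*)$ by \eqref{w1.int}.

The other two terms are supported in $r_*\leq|x|\leq2r_*$, and $\int|\partial X|\leq C/N$. Set $q=\psi(b_i)/N$ and $h=\nabla V_i(p_i)\cdot x-q\Gamma$. On this annulus, \eqref{u.exp}, \eqref{r.grad} and \eqref{sol.bd} give
\[
f_\pm=\pm\tau b_i+O(\tau\eps),\qquad\partial f_\pm=\pm\tau\,\partial h+O(\tau\eps).
\]
Hence $\mathcal G=\frac{\tau^2}2(|\partial h|^2-\langle\Rc(p_i)b_i,b_i\rangle)+O(\tau^2\eps)$. The constant term integrates to zero against $\partial_jX^j$. Up to an error $O(\tau^k\eps)$, each sheet thus contributes
\[
\tau^2\int\tfrac12|\partial h|^2\,\partial_jX^j-\langle\partial_lh,\partial_jh\rangle\,\partial_lX^j .
\]
The terms quadratic in the linear part of $h$ integrate to zero. The terms quadratic in $\Gamma$ vanish by parity. Of the three cross terms, two cancel because $\Gamma$ and the cutoff are radial. The remaining one is
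\[
\tau^2\langle q,\nabla_eV_i(p_i)\rangle\int\partial\Gamma\cdot\partial\big(\eta(|x|/r_*)\big)=\tau^2\langle q,\nabla_eV_i(p_i)\rangle .
\]
Adding the two sheets gives $\delta_X|S'|=2\tau^k\langle\psi(b_i),\nabla_eV_i(p_i)\rangle+O(\tau^k\eps)$. Since $b_i=V_i(p_i)+O(d^2)$, the result follows from \eqref{force1}.
\end{proof}

\section{Maximizing the volume}\label{max.sec}

Let $A_0$, $a$, $\theta$ and $r_0$ be as in Proposition \ref{opt.prop}. We take $\delta$ small depending only on $\Sigma$ and $J$; three smallness conditions are imposed below. Define the compact set
\[
\mathcal D=\big\{(y,p):\ \mathrm{sep}(p)\geq\delta d,\ \ F(y,\mu_p)\geq F_*-1,\ \ |b_i|\geq\theta\text{ for all }i\big\}\subset\U_{\theta/2}.
\]

We first check that $\mathcal D$ contains nearly optimal configurations. Given $(y,\mu)\in\K$, cut $\Sigma$ into small cells, and place in each cell a proportion of the $N$ points equal to its $\mu$-measure, up to rounding. Since $\mu\leq A_0$, for small $\delta$ these points can be chosen $\delta d$-separated. If the cells shrink slowly as $N\to\infty$, then $\mu_p\to\mu$, and all the points approach $\{|v|=a\}$. By Lemma \ref{min.lem}, $(y,p)\in\mathcal D$ for large $N$ and $F(y,\mu_p)\to F_*$.

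For each large $N$, let $(y_N,p)$ maximize $\V$ on $\mathcal D$, and write $v_N=v(y_N,\mu_p)$. Since $F\leq F_*$, Lemma \ref{vol.lem} gives
\begin{equation}\label{near.opt}
F(y_N,\mu_p)\to F_* .
\end{equation}
Thus every subsequence has a further subsequence along which
\begin{equation}\label{limit}
(y_N,\mu_p)\to(y,\mu)\in\K,\qquad v_N\to v=v(y,\mu)\ \text{ in }C^1,\qquad\xi\to0 .
\end{equation}

We will move the points one at a time, using the following observation. Suppose that all the points other than $p_i$ are $\delta d$-separated. The balls $B_{\delta d/4}(p_j)$, $j\neq i$, are then disjoint. Any path with endpoints outside these balls can be diverted along their boundaries so that it avoids them. This multiplies its length by a bounded factor and displaces it by at most $\delta d$. The separation stays above $\delta d/5$ as $p_i$ moves along the diverted path.

\subsection{The necks do not vanish}

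\begin{lemma}\label{size.lem}
For large $N$, we have $|v_N(p_i)|>\frac32\theta$ for all $i$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of indices for which this fails, and suppose that $\mathcal B\neq\emptyset$ along a subsequence satisfying \eqref{limit}. Since $\mu$ is concentrated on $\{|v|=a\}$, the set $\mathcal B$ has $o(N)$ elements.

The points $p_i$, $i\in\mathcal B$, lie in the compact set $\{\theta/2\leq|v|\leq2\theta\}$. This set meets finitely many components of $\{v\neq0\}$. In each of them, fix a ball as in Proposition \ref{opt.prop}(iii). By compactness there are $\vartheta\in(0,\theta/2)$ and $L<\infty$ with the following property: each point of this set can be joined to every point of the corresponding ball by a path of length at most $L$ in $\{|v|>2\vartheta\}$.

Any $N$ balls of radius $\delta d$ have total volume at most $C\delta^k$. We take $\delta$ so small that they cannot cover a ball of radius $r_0$. We can then move the points $p_i$, $i\in\mathcal B$, in turn along diverted paths, each to a position where $|v|\geq3\theta$ and whose distance from all the other points is at least $\delta d$.

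Only $o(N)$ points move. So for all the configurations visited, the densities converge to $\mu$, the values of $F$ converge to $F_*$, and the minimizers converge to $v$ in $C^1$. In particular, these configurations lie in $\U_\vartheta$ for large $N$. By Proposition \ref{force.prop} and Lemma \ref{field.lem}(i), the force on the moving point is $\tau^k(\frac{2\kappa}k\nabla|v|^k+o(1))$. Each move therefore increases $\V$ by at least
\[
\tau^k\Big(\frac{2\kappa}k(3^k-2^k)\theta^k-o(1)\Big)>0 .
\]
At the points that were not moved, the new minimizer has norm at least $\frac32\theta-o(1)$. The final configuration thus belongs to $\mathcal D$, contradicting maximality.
\end{proof}

\subsection{The necks do not collide}

\begin{lemma}\label{sep.lem}
If $\delta$ is small enough, then $\mathrm{sep}(p)>\delta d$ for large $N$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence satisfying \eqref{limit}, some $p_i$ has a neighbor at distance $\delta d$. Let $V=V_i$, so that $V\to v$ in $C^1$ and
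\[
JV=\xi-\frac1N\sum_{j\neq i}\beta_j\psi(v_N).
\]
For large $N$ we have $\langle\psi(v_N),V\rangle\geq\frac12\kappa\theta^k$ on the support of each $\beta_j$. Put
\[
h=|V|^2-4a^2r_0^{-2}\,\dist(\cdot,p_i)^2 .
\]
On $B_{2r_0}(p_i)$ it follows that
\begin{equation}\label{subharm}
\Delta h\geq-C_1+\frac{\kappa\theta^k}N\sum_{j\neq i}\beta_j,
\end{equation}
where $C_1$ is independent of $\delta$. Since $|V|^2\leq2a^2$, the maximum of $h$ on $B_{2r_0}(p_i)$ is attained at a point $x\in B_{r_0}(p_i)$.

We claim that $x$ is far from the other points. Let $s=\min_{j\neq i}\dist(x,p_j)$, and suppose that $s\leq d/4$. Let $G_0$ be the Dirichlet Green's function of $-\Delta$ on $B_d(x)$ with pole $x$. It has integral at most $Cd^2$, and $G_0\geq c\,\dist(x,\cdot)^{2-k}$ on $B_{d/2}(x)$. Since $h(x)$ is at least the maximum of $h$ on $\partial B_d(x)$, Green's formula gives $\int G_0\,\Delta h\leq0$. By \eqref{subharm},
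\[
\frac1N(s+\rho)^{2-k}\leq C_2d^2,
\]
with $C_2$ independent of $\delta$. In all cases, then, $s+\rho\geq c_1d$ for some $c_1\in(0,\frac14]$ independent of $\delta$. Taking $\delta\leq c_1/4$, we obtain $s\geq3\delta d$.

Since $p_i$ has a neighbor at distance $\delta d$, the distance $\ell=\dist(x,p_i)$ is at least $2\delta d$. From $h(x)\geq h(p_i)$ and $|V(p_i)|\geq\theta$ we get
\[
|V(x)|^k-|V(p_i)|^k\geq c\,\ell^2\geq c\,\delta d\,\ell .
\]

Now move $p_i$ to $x$ along a diverted geodesic, of length at most $C\ell$. By Lemma \ref{size.lem} and Proposition \ref{opt.prop}(ii), all the configurations visited lie in $\U_{\theta/2}$, and the final one lies in $\mathcal D$. By Lemma \ref{field.lem}(iii), the section $V_i$ of each of these configurations equals $V+O(d^2)$ in $C^1$. Proposition \ref{force.prop} then shows that $\V$ increases by at least
\[
\tau^k\,\ell\,(c\,\delta d-C\eps).
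\]
This is positive for large $N$, because $\eps\ll d$. Again we have contradicted maximality.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{main.thm} and \ref{geom.thm}]
By \eqref{near.opt} and Lemmas \ref{size.lem} and \ref{sep.lem}, for large $N$ the maximizer $(y_N,p)$ is an interior point of $\mathcal D$. It is therefore a critical point of $\V$, and $\Sigma_N=S'(y_N,p)$ is minimal by Lemma \ref{crit.lem}. Lemma \ref{vol.lem} and \eqref{near.opt} give the volume expansion, with $c_\Sigma=-F_*$.

The separation bound, the equation for $v$ and part (i) of Theorem \ref{geom.thm} follow from the definition of $\mathcal D$, from \eqref{limit} and from Proposition \ref{opt.prop}. Parts (ii) and (iii) follow from the construction of $S$ together with \eqref{u.exp} and \eqref{sol.bd}. The necks have total volume $O(N\tau^k)=o(1)$, and on the sheets $\int|\nabla f_\pm|^2=O(\tau^2)$. Hence $\Sigma_N\to2\Sigma$ as varifolds.

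For (iv), note that the necks are embedded. Over $2\Lambda\tau\leq|x|\leq\rho$ we have $\frac1{2\tau}(f_+-f_-)=U_{b_i}(x/\tau)+o(1)$, which does not vanish. Outside the balls $B_\rho(p_i)$, the same quantity equals $v+o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere.cor}]
On a great $k$-sphere in $\Sph^n$, the Jacobi operator acts as $-\Delta-k$ on each normal component. So great spheres are unstable, and their Jacobi fields are exactly the tangent vectors to the compact manifold of great spheres. By \cite[Section 3]{White91}, every metric near the round one admits an embedded minimal $k$-sphere $\Sigma$ close to a great sphere. After shrinking $\mathcal O$, this sphere is unstable and $|\Sigma|<\frac32|\Sph^k|$.

By White's bumpy metrics theorem \cite{White17}, for a comeager set of smooth metrics every closed immersed minimal submanifold is nondegenerate. Nondegenerate minimal submanifolds persist under perturbation of the metric. Theorem \ref{main.thm} therefore applies on an open dense subset of $\mathcal O$, and in this case $\Sigma_N\cong\#_{N-1}(\Sph^1\times\Sph^{k-1})$.

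Finally, these immersions are simple, since $\Sigma_N$ is connected and the points of its necks have a single preimage. By \cite{White19}, for a comeager set of smooth metrics every simple minimal immersion of a closed manifold is self-transverse. When $n>2k$, such an immersion is an embedding.
\end{proof}

\end{document}
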